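# The surgery map for homology equivalences of 3–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis and Levine bounded the finite type invariants of homology equivalences to a closed 3–manifold $N$ by a space of $\pi_1N$–decorated trivalent graphs. We show that this bound is sharp over $\mathbb Q$ in all degrees when $N$ is spherical. When $N$ is hyperbolic it is sharp in degrees at most 4, and in a range of degrees that tends to infinity with the injectivity radius. For every other $N$ it fails to be sharp in every even degree $\ge 6$.

## 1 Introduction

In this paper we ask when the upper bound of Garoufalidis and Levine [GL] for finite type invariants is attained. They fix a closed 3–manifold $N$, filter the manifolds that are homology equivalent to it over $\pi=\pi_1N$, and construct a *surgery map* $\Psi$ from $\pi$–decorated graphs onto the graded quotients. For $N=S^3$ this map is a rational isomorphism [LMO, Le], and one would like the same for every $N$. The answer turns out to depend on which of three classes $N$ belongs to.

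1. If $N$ is *spherical*, $\Psi$ is an isomorphism in all degrees.
2. If $N$ is *hyperbolic*, $\Psi$ is an isomorphism in a range of degrees, and in every degree it is injective on graphs with free holonomy.
3. For all *other* $N$, it has a kernel, produced by an essential sphere or torus.

The closest earlier work is that of Kodani and Watanabe [KoW], who constructed a two-loop invariant for spherical $N$ and conjectured a lower bound in degree 2, and a preprint of Watanabe [W] on the 3–torus. We compare our results with these in Section 2.

Our invariants are configuration space integrals, as in [AS, Ko, BC], and we evaluate them on surgeries by the localization method of Kuperberg–Thurston and Lescop [KT, L1]. For infinite $\pi$ there is no closed propagator with finite support in $\pi$. We keep the support finite and give up closedness, as in effective Chern–Simons theory [Co, CM]. The resulting error is cancelled by counterterms on $N$, whose existence is a question about the homology of $\pi^k$.

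One case is left open. We do not decide whether $\Psi$ is injective in degrees $\ge6$ for every hyperbolic manifold.

## 2 The surgery map

Let $N$ be a closed, connected, oriented 3–manifold. A degree one map $f\colon M\to N$ is a $\mathbb Z\pi$–*homology equivalence* if it induces an isomorphism on the homology of the $\pi$–covers $\tilde M$ and $\tilde N$. Let $\mathcal K(N)$ be the set of those obtained from the identity by surgery on Y–links, taken modulo the equivalence relation of [GL]. When $\pi_2N=0$, this relation is homotopy together with orientation preserving diffeomorphism of $M$. All leaves are assumed null-homotopic in $N$.

For a Y–link $G=G_1\cup\dots\cup G_m$ in $M$, let $M_S$ be the result of surgery on the $G_i$ with $i\in S$, and put $[M,G]=\sum_S(-1)^{|S|}M_S$. The brackets with $m\ge n$ span a subspace $\mathcal F_n$ of $\mathbb Q\mathcal K(N)$. Set $\mathcal G_n(N)=\mathcal F_n/\mathcal F_{n+1}$.

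Let $\mathcal A_n(\pi)$ be the rational vector space spanned by vertex-oriented trivalent graphs with $n$ vertices and a homotopy class of maps to $N$, modulo AS and IHX. Embedding such a graph $\Gamma$ as a clover, and inserting a Hopf pair of leaves in each edge, gives a Y–link $G$. By [GL, Theorem 2], the rule $\Gamma\mapsto[N,G]$ defines a surjection
$$\Psi_n\colon\mathcal A_n(\pi)\to\mathcal G_n(N).$$
Both sides vanish for odd $n$, so we take $n$ even. The *holonomy* of a connected graph is the image of its fundamental group in $\pi$, up to conjugacy. AS and IHX preserve the holonomies of the components. The trivial group counts as free.

**Theorem 1.** *If $N$ is spherical, then $\Psi_n$ is an isomorphism for all $n$.*

**Theorem 2.** *Let $N$ be hyperbolic. For all $n$, the kernel of $\Psi_n$ lies in the span of the graphs having a component with non-free holonomy. The map $\Psi_n$ is an isomorphism if $n\le4$, or if every subgroup of $\pi$ generated by $n/2$ elements is free.*

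**Theorem 3.** *If $\pi_2N\neq0$, then $\Psi_n$ has a nonzero kernel for all even $n\ge2$. If $N$ is aspherical and not hyperbolic, then $\Psi_n$ has a nonzero kernel for all even $n\ge 6$.*

By geometrization these theorems cover all $N$. The standard facts we use about 3–manifold groups, such as residual finiteness, can be found in [AFW].

Kapovich and Weidmann [KW] proved that an $m$–generated group of isometries of a $\delta$–hyperbolic space is either free or has a nontrivial element of translation length at most $\delta C(m)$. So the freeness hypothesis in Theorem 2 holds once the injectivity radius exceeds a constant depending only on $n$. By residual finiteness, this can be achieved in a finite cover. The hypotheses of Theorem 3 pass to finite covers, and we obtain:

**Corollary 2.1.** *Fix an even $n\ge6$. Then $\Psi_n$ is an isomorphism for some finite cover of $N$ if and only if $N$ is spherical or hyperbolic.*

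**Remark 2.2.** For spherical $N$, Kodani and Watanabe computed $\dim\mathcal A_2(\pi)$ and conjectured a smaller number as a lower bound for $\dim\mathcal G_2(N)$ [KoW]. For the Poincaré sphere these numbers are 65 and 56. Theorem 1 proves their inequality and shows that the larger number is the true dimension.

**Remark 2.3.** For $N=T^3$, Theorem 3 contradicts the isomorphism announced in [W]. Our relation is a graph with a separating edge. Such graphs become zero when edges may be labelled by the quotient field of $\mathbb Q\pi$, which is the coefficient system used there.

## 3 Invariants from propagators

In this section $N$ is aspherical or spherical and coefficients are real. We show that a weight system $w\in\mathcal A_n(\pi)^*$ comes from an invariant as soon as it extends to diagrams with legs.

### 3.1 Propagators

For $f\colon M\to N$ in $\mathcal K(N)$, let $P(M)=\tilde M\times_\pi\tilde M$. A point of $P(M)$ is a pair $(x,y)\in M^2$ with a homotopy class of paths from $f(x)$ to $f(y)$. The constant paths over the diagonal form a copy $\Delta$ of $M$. Blowing up $\Delta$ gives a manifold $\hat P(M)$ whose boundary is the tangent sphere bundle $SM$.

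Call a form *odd* if exchanging $x$ and $y$ changes its sign. A metric connection $\nabla$ on $TM$ has a global angular form $\eta$ on $SM$, which is closed, odd, and has integral 1 on the fibres [BC]. We orient $\Delta$ so that it is dual to the coboundary of $\eta$.

Fix an odd, closed, compactly supported 3–form $K$ on $P(N)$ dual to $\Delta$, and put $K_M=(f\times f)^*K$. A *propagator* is an odd, compactly supported 2–form $\omega$ on $\hat P(M)$ with
$$\omega|_{SM}=\eta,\qquad d\omega=K_M .$$

**Lemma 3.1.** *Propagators exist. Given a path of maps $f$ and connections $\nabla$, any propagators at its ends extend to a propagator on $\hat P(M)\times[0,1]$.*

*Proof.* The compactly supported forms on $\hat P$ that vanish on the boundary compute $H^*_c(P,\Delta)$. The exchange fixes $\Delta$ pointwise, so the odd part of this group is the odd part of $H^*_c(P)$. Hence the obstruction to finding an odd primitive of an odd closed 3–form, with prescribed compatible boundary values, lies in $H^3_c(P)$. For a family with prescribed ends it lies in $H^3_c(P\times(0,1))=H^2_c(P)$.

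The map $P(M)\to P(N)$ is a proper homology equivalence of degree one which takes $[\Delta]$ to $[\Delta]$. So $K_M$ is dual to $\Delta$, and the first obstruction vanishes. The second lies in $H^2_c(P(M))\cong H_4(P(N))$. This group is zero, because $P(N)$ is homotopy equivalent to $N$ or is covered by $S^3\times S^3$. ∎

### 3.2 Diagrams with legs

A *diagram* over $(p_1,\dots,p_k)\in N^k$ is a vertex-oriented unitrivalent graph with $k$ numbered legs, together with a homotopy class of maps to $N$ taking the end of leg $i$ to $p_i$. Each component must contain a trivalent vertex, and the *degree* is the number of these vertices. Diagrams of degree $n$, modulo AS and IHX, form a local system $\mathcal B_k$ on $N^k$, with $\mathcal B_0=\mathcal A_n(\pi)$.

A point of $P(N)$ over $(p_i,p_j)$ allows us to join legs $i$ and $j$ of a diagram $D$, giving a diagram $D_{ij}$. In the formula below, $K_{ij}$ is the value of $K$ at this point, and we sum over all such points. The sum is finite.

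**Definition 3.2.** An *extension* of $w$ is a sequence $T=(T_k)$ of $k$–forms on $N^k$ with values in $\mathcal B_k^*$, alternating under simultaneous permutation of points and legs, such that $T_0=w$ and
$$dT_k(D)+\sum_{i<j}(-1)^{i+j-1}K_{ij}\wedge T_{k-2}(D_{ij})=0.\tag{1}$$

**Theorem 4.** *If $w$ has an extension, there is an invariant $Z\colon\mathcal K(N)\to\mathbb R$ with $Z(\mathcal F_{n+1})=0$ and $Z\circ\Psi_n=\pm w$.*

The sign depends only on conventions. The proof occupies the rest of the section.

### 3.3 The invariant

Take $n$ vertices, each with three ordered half-edges. A *matching* $\mathfrak m$ is a set of disjoint pairs among the $3n$ half-edges. It defines a graph whose $k$ legs are the unpaired half-edges. List the pairs first and the legs afterwards, and let $\operatorname{sgn}\mathfrak m$ be the sign of this reordering of the half-edges.

Let $C_{\mathfrak m}$ be the covering of the compactified configuration space of $n$ points in $M$ [AS] on which each edge is given a class of paths in $N$. For a loop we omit the constant class, whose diagram vanishes by AS. Each edge $e$ gives a map $C_{\mathfrak m}\to\hat P(M)$, and hence a form $\omega_e$. Each point of $C_{\mathfrak m}$ gives a diagram $D$, whose legs end at the images under $f$ of their vertices. Set
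$$I_T=\frac1{n!\,6^n}\sum_{\mathfrak m}\operatorname{sgn}\mathfrak m\int_{C_{\mathfrak m}}\bigwedge_e\omega_e\wedge T_k(D).\tag{2}$$
The integrands have compact support and degree $3n$. Each term is independent of the chosen listing, because $\omega$ is odd and $T_k$ is alternating.

Consider a boundary face on which a set $B$ of vertices collapses. Call an edge *singular* if it joins two vertices of $B$ and its path becomes constant. The following lemma is Kontsevich's [Ko]. It applies to any graph with valences at most three, and to any extra factors that depend only on the positions of the vertices.

**Lemma 3.3.** *The integral over the face vanishes unless either (a) $B$ consists of two vertices joined by exactly one singular edge, or (b) the singular edges make $B$ a connected trivalent graph.*

*Proof.* The face is a bundle whose fibre is the space of configurations of $B$ in a tangent space, modulo translation and scaling. Only the singular edges vary along the fibre, each through $\eta$.

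If the singular graph is disconnected, translate one component. If $|B|\ge3$ and some vertex is univalent in it, slide that vertex along its edge. In both cases a nonzero vertical vector field annihilates the integrand. If a vertex $y$ is bivalent, with neighbours $u$ and $v$ (possibly equal), then $y\mapsto u+v-y$ preserves the integrand and reverses the orientation of the fibre. ∎

Now apply Stokes' theorem to a family as in Lemma 3.1. The terms in which $d$ falls on an edge are indexed by the matching with that edge cut. By (1), they cancel the terms in which $d$ falls on $T$.

On a face of type (a), cyclically permute three of the four half-edges adjacent to the collapsing edge. This gives three matchings with the same sign and the same forms, and their diagrams add up to zero by IHX. If two of the four half-edges are joined by a constant path, then each of the three terms is omitted or vanishes by Lemma 3.3.

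On a face of type (b), $B$ is a component without legs and with trivial holonomy. The fibre integral is a 4–form on $M\times[0,1]$ given by an invariant polynomial in the curvature, so it is a universal multiple of $p_1$ [AS, BC]. Define
$$s(M,\nabla)=\int_Xp_1-3\,\operatorname{sign}X,$$
where $\partial X=M$ and $\nabla$ is extended over $X$ as a product near the boundary. The signature theorem shows that $s$ is well defined. We have proved that
$$\frac{d}{dt}I_T=\frac{ds}{dt}\,I_{\xi T}.$$
Here $\xi$ is a universal series of connected graphs with trivial holonomy and degrees at least 2, and $(\xi T)(D)=T(\xi\sqcup D)$ is a sum of extensions of lower degree. Therefore the finite sum
$$Z=\sum_{j\ge0}\frac{(-s)^j}{j!}\,I_{\xi^jT}\tag{3}$$
is an invariant of the class of $f$ in $\mathcal K(N)$.

### 3.4 A surgery formula

Let $G=G_1\cup\dots\cup G_m$ be a Y–link in $M$. Choose nested regular neighbourhoods $H_i\subset U_i\subset V_i$ of $G_i$, with the $V_i$ disjoint. Since the leaves are null-homotopic in $N$, we may take $f$ constant on each $V_i$. The square $V_i\times V_i$ has one lift to $P(M)$ that meets $\Delta$, which we call its *central sheet*.

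Surgery replaces $H_i$ by a homology handlebody $H_i'$. We extend $f$ over $H_i'$ by a constant and fix an extension of $\nabla$. Choose closed 1–forms $a_l$ on $U_i$ with disjoint supports, dual to the three leaves $l$ of $G_i$. They extend from $U_i\smallsetminus H_i$ to closed forms on $H'_i$, still called $a_l$. The product of the three has integral $\pm1$ over $H_i'$, because $H_i'\cup -H_i$ is a 3–torus; see [KT, L1].

**Lemma 3.4.** *The manifolds $M_S$ have propagators $\omega_S$ with the following properties.*

*(a) Outside the central sheet of $V_i$, and for $x,y\notin H_i\cup H'_i$, the form $\omega_S(x,y)$ does not depend on whether $i\in S$.*

*(b) Outside the central sheets, for $x$ in $H_i$ or $H_i'$, the form $\omega_S(x,y)$ is a combination of $1$ and the $a_l(x)$, with forms in $y$ as coefficients. If also $y$ is in $H_j$ or $H_j'$, it equals $\pm\sum \operatorname{lk}(\tilde l,\tilde l')\,a_l(x)a_{l'}(y)$, where $\tilde l,\tilde l'\subset\tilde M$ are the lifts determined by the sheet.*

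*Proof.* On forms on $U_i$, let $\Pi\alpha=\alpha(p)+\sum_l(\int_l\alpha)\,a_l$, where $p$ is a base point. Choose a continuous operator $h$ with $dh+hd=1-\Pi$. Let $\chi$ be supported in the interior of $U_i$ and equal to 1 near $H_i$. The chain map $1-d\chi h-\chi hd$ is the identity outside $U_i$ and equals $\Pi$ near $H_i$.

Apply this map on all lifts of all the $U_i$, and for $i\in S$ use the extended forms $a_l$ on $H'_i$. This defines an equivariant chain map $\Phi_S$ from forms on $\tilde M$ to forms on $\tilde M_S$. It preserves pullbacks from $\tilde N$, since $f$ is constant on the $V_i$.

Let $\omega$ be a propagator for $M$. Let $\psi_i$ be supported in the interior of $V_i$ and equal to 1 near $U_i$. Put $\rho_i=\psi_i(x)\psi_i(y)\,\omega$ on the central sheet of $V_i$, and zero elsewhere. Both $\omega^\circ=\omega-\sum\rho_i$ and $d\rho_i$ vanish near $U_i\times U_i$ in that sheet. Thus they are smooth wherever $\Phi_S$ acts, and we may apply $\Phi_S$ to them in both variables.

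A homology handlebody $V$ has $H^3_c(\operatorname{int}V\times \operatorname{int} V)=H_3(V\times V)=0$. So, as in Lemma 3.1, the form $\Phi_S^{\otimes2}d\rho_i$ has an odd primitive $\rho_{i,S}$ supported in the central sheet, with boundary value $\psi_i^2\eta$. We choose it to depend only on whether $i\in S$. Then
$$\omega_S=\Phi_S^{\otimes2}\omega^\circ+\sum_i\rho_{i,S}$$
is a propagator. It satisfies (a) and the first part of (b).

In the second part of (b), the coefficient is $\int_{\tilde l\times\tilde l'}\omega$. Let $\Sigma\subset \tilde M$ be a surface bounded by $\tilde l$. By Stokes' theorem the coefficient is, up to sign, the linking number plus $\int_{\Sigma\times\tilde l'}K_M$. The last integral is zero because $f$ is constant on $l'$. ∎

*Proof of Theorem 4.* Suppose $m\ge n$, and form the alternating sum of (2) over $S$ using these propagators. By (a), a configuration cancels in this sum if some $V_i$ contains no vertex, or contains just one vertex and that vertex lies outside $H_i\cup H_i'$. So the sum is zero for $m>n$. For $m=n$, only configurations with one vertex in each $H_i$ or $H_i'$ remain.

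Such a vertex needs a 3–form. A leg supplies no positive degree, since $f$ is constant there, and by (b) each half-edge supplies at most one $a_l$. So only graphs without legs contribute. The three $a_l$ have zero product on $H_i$, so only $S=\{1,\dots,n\}$ contributes. The result is $\pm w$ evaluated on the sum over all ways of pairing the leaves, weighted by their equivariant linking numbers. The $n!\,6^n$ ways of assigning vertices and half-edges cancel the factor in (2). For the Y–link of a graph $\Gamma$, the only pairing with nonzero weight is $\Gamma$ itself, and we get $\pm w(\Gamma)$.

It remains to handle the terms of (3) with $j\geq 1$. The argument above shows that an integral (2) of degree $n'$ is a polynomial of degree at most $n'$ in the indicator variables of $S$. The function $s(M_S)$ has degree at most 1 in these variables. Indeed, the curvature integral over the trace of the surgery is a sum of local terms, and the trace has signature zero because its linking matrix is $\left(\begin{smallmatrix}0&I\\ I&*\end{smallmatrix}\right)$. So the $j$th term of (3) has degree at most $j+(n-2j)<n$, and it does not contribute to $[M,G]$. ∎

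## 4 Hyperbolic manifolds

In this section $N$ is hyperbolic. We construct extensions by obstruction theory, using the following vanishing result.

**Proposition 4.1.** *Let $k\ge1$, and let $\mathcal C$ be the local system on $N^k$ spanned by the connected diagrams of a given degree with holonomy conjugate to $\Lambda$. Assume that $\Lambda$ is free, or that the diagrams have two loops. Then $H_j(N^k;\mathcal C)=0$ for $j>k$, except possibly when $\Lambda=1$, $k=2$ and $j=3$. In that case exchanging the two legs acts trivially.*

*Proof.* Regard the fibre of $\mathcal C$ over $(p,\dots,p)$ as a $\pi^k$–module. The paths in a diagram from a fixed vertex to its legs determine cosets $(\Lambda g_1,\dots,\Lambda g_k)$, up to a common left translation. AS and IHX preserve this datum. So $\mathcal C$ is induced from the subgroup
$$\Omega=\{(g_1,\dots,g_k) : \text{the } g_i \text{ normalize }\Lambda\text{ and are congruent mod }\Lambda\}.$$

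*Trivial holonomy.* If $\Lambda=1$, then $\Omega$ is the diagonal. It acts trivially on the space $F(k)$ of connected undecorated diagrams of the given degree, so the homology is $H_j(N)\otimes F(k)$. Vogel showed that $F(1)=0$ and that exchanging legs acts trivially on $F(2)$ [V, Section 4]. This settles the case.

*Nontrivial free holonomy.* By tameness and the covering theorem, a finitely generated subgroup of $\pi$ is convex cocompact or is a virtual fibre group [AFW]. So $\Lambda$ is convex cocompact, and therefore has finite index in its normalizer. Hence $\Omega$ contains $\Lambda^k$ with finite index. Since $\Lambda^k$ has cohomological dimension $k$, Shapiro's lemma gives the result.

*Two loops, $\Lambda$ not free.* Here $\Lambda$ has trivial centralizer. A diagram consists of a *core*, which is a theta graph or a dumbbell, with rooted trees attached to its edges. For a core $C\to N$, let $\mathcal M(C)$ be the span of these attachments, modulo the relations that leave $C$ unchanged. These relations let us slide all roots off an edge that is not a loop. So $\mathcal M(C)\cong\mathcal M(R)$, where $R$ is the rose obtained by collapsing that edge; compare [Ku].

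The remaining IHX relations are indexed by roses. Each expresses a dumbbell in terms of two theta graphs, and each dumbbell occurs in exactly one of them. Thus $\mathcal C$ is a direct sum, over theta cores, of coinvariants of $\mathcal M(C)$ under finite groups. It suffices to show that $\mathcal M(R)$ has a free resolution of length one over $\pi^k$.

Let $E$ have basis $\pi\times\{1,\dots,k\}$. Let $L$ be the free Lie algebra on $E$, and $U$ the tensor algebra. The holonomies $a,b$ of the petals act on $E$ by left multiplication, and $L$ acts on $U\otimes U$ by
$$x(u\otimes v)=(xu-u\,a(x))\otimes v+u\otimes(xv-v\,b(x)).$$
The module $\mathcal M(R)$ is the part of the coinvariants $(U\otimes U)_L$ in which each leg occurs once.

On the associated graded of the Poincaré–Birkhoff–Witt filtration, $x$ acts as multiplication by $(x-a(x),\,x-b(x))\in L\oplus L$. This is nonzero for $x\ne0$, since the infinite group $\Lambda$ acts freely on nonempty words. So $U\otimes U$ is a free module over the enveloping algebra of $L$. As $L$ is free on $E$, the sequence
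$$0\to E\otimes U\otimes U\to U\otimes U\to(U\otimes U)_L\to0$$
is exact. The parts of the first two terms in which each leg occurs once are free over $\pi^k$. ∎

*Proof of Theorem 2.* We solve (1) by induction on $k$. The sum in (1) is alternating. It is also closed, by the previous equation and because the 3–forms $K_{ij}$ anticommute. So the obstruction to finding $T_k$ is a functional on the alternating part of $H_{k+1}(N^k;\mathcal B_k)$.

The system $\mathcal B_k$ is a sum of external tensor products of systems of connected diagrams with legs, and of spaces of closed graphs. By the Künneth formula, a class of degree $k+1$ must involve a component with $k'$ legs that carries homology of degree greater than $k'$. If Proposition 4.1 applies to every component with legs, such a class is fixed by a transposition, and its alternating part is zero.

A connected diagram with $r$ loops and $k'\ge1$ legs has degree $2r-2+k'$, so $r\le n/2$. Hence Proposition 4.1 applies to every such component if $n\le4$, or if all subgroups generated by $n/2$ elements are free. Then every $w$ has an extension, and $\Psi_n$ is injective by Theorem 4.

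For general $n$, suppose that $w$ vanishes on all graphs having a component with non-free holonomy. Joining legs can only enlarge holonomy, and a group with a non-free subgroup is not free. So we may set $T_k=0$ on all diagrams having such a component. Proposition 4.1 applies to the others. Thus $w$ extends, and by Theorem 4 it vanishes on $\ker\Psi_n$. ∎

## 5 Spherical manifolds

In this section $\pi$ is finite and $\tilde M$ is a homology sphere. Instead of using legs, we cancel the error terms by explicit corrections. Their two-loop form goes back to Bott and Cattaneo [BC], who treated the trivial local system.

Let $\mu$ be a 3–form on $N$ with integral 1 over $\tilde N$, and use the same letter for its pullbacks. We take $K=\pm(\mu(y)-\mu(x))$. Call a propagator *normalized* (compare [BC, CM]) if
$$\theta(x):=\int_{y\in\tilde M}\omega(x,y)\,\mu(y)=0.\tag{4}$$
For any propagator, Stokes' theorem shows that $d\theta$ is a constant multiple of $\mu$. Since $\mu$ is not exact, $\theta$ is closed. Then $\omega-\theta(x)+\theta(y)$ is a normalized propagator. The same correction works in families, and it leaves normalized ends unchanged. From now on all propagators are normalized.

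We write each integral in (2) as a sum over $\pi$–labellings of the edges, with the vertices ranging over $\tilde M$, divided by $|\pi|^n$.

A *marking* of a trivalent graph is a set $J$ of pairwise non-adjacent vertices without loops, together with a choice of one edge at each, its *stem*. For $y\in J$, orient its three edges toward $y$. Let $x$ be the other end of the stem, and $u,v$ the other ends of the remaining edges, each translated by its label. We make the replacement
$$\omega(x,y)\,\omega(u,y)\,\omega(v,y)\ \rightsquigarrow\ \epsilon\,\mu(x)\,\omega(u,y)\,\omega(y,y')\,\omega(v,y'),$$
where $y'\in\tilde M$ is a new integration variable and $\epsilon$ is a universal sign fixed below. Thus the stem is deleted, $x$ carries the form $\mu$, and $y$ becomes a *chain* of two bivalent vertices. Edges that do not meet $J$ are called *ordinary*.

Define $I_w$ by formula (2), using only matchings without legs, with weight $w(D)$, and summing also over all markings. All integrals are taken over the compactified configuration space of the $n+|J|$ points.

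**Lemma 5.1.** *For a suitable $\epsilon$, every family satisfies $\frac d{dt}I_w=\frac{ds}{dt}I_{\xi w}$.*

*Proof.* Lemma 3.3 applies. Faces of type (b) come from unmarked components and give the right side. Faces of type (a) on ordinary edges cancel by IHX, with the marking carried along.

A chain has three faces of type (a). The two on which $y'$ meets $y$ or $v$ cancel each other, because $\omega(y,v)+\omega(v,y)=0$. After renaming $y'$ as $y$, the third leaves the factor
$$\pm\epsilon\,\mu(x)\,\omega(u,y)\,\omega(v,y),\tag{5}$$
with a sign that does not depend on the rest of the graph.

In an interior term, $d$ deletes an edge and places $\mu$ at one of its ends. If the edge belongs to a chain, a chain vertex is left with a single edge. The integral over that vertex vanishes by (4) if it carries $\mu$, and by degree if it does not. An ordinary loop contributes nothing, since $\mu$ is $\pi$–invariant.

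So suppose that an ordinary edge from $x$ to $y$ is deleted, with $\mu$ placed at $x$. There are four cases.

- If $y$ has a loop, the integral over $y$ vanishes by degree.
- If $y$ is the end of a stem, then it carries $\mu$ and at most one edge. The term vanishes by (4), or because $\mu^2=0$.
- If $y$ is not the end of a stem but is adjacent to a chain, then $y$ and the two chain vertices meet at most four edges. These supply degree at most $8<9$, so the term vanishes.
- Otherwise $y$ can be added to the marking, with the deleted edge as its stem. The term is then, up to a universal sign, the term (5) of this larger marking.

Each term (5) arises exactly once in the last case. We choose $\epsilon$ so that they cancel. ∎

*Proof of Theorem 1.* By Lemma 5.1, formula (3) again defines an invariant. We check that the surgery formula still holds.

The form $\mu$ vanishes on the $V_i$. So for the propagators of Lemma 3.4 the integral (4) equals $\Phi_S\theta=0$, and they are normalized.

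Consider a term with $J\ne\emptyset$ in the alternating sum for $m\ge n$ Y–graphs. Of its $n+|J|$ points, $|J|$ distinct ones carry $\mu$ and so lie outside all the $V_i$. As before, a configuration cancels unless $m=n$ and each of the other $n$ points lies in its own $H_i$ or $H_i'$. These points include the chain vertices. By Lemma 3.4(b), a bivalent vertex there receives a form of degree at most 2, so the term is zero.

The terms with $J=\emptyset$, and the corrections in (3), are treated as in the proof of Theorem 4. Hence every $w\in\mathcal A_n(\pi)^*$ equals $\pm Z\circ\Psi_n$ for an invariant $Z$ that vanishes on $\mathcal F_{n+1}$. So $\Psi_n$ is injective. ∎

## 6 Relations from spheres and tori

In this section we prove Theorem 3. The relations from spheres are related to the wrapping relation of [GK] and to the indeterminacy in [L2]. Those from tori are a version of the string bracket [CS]; tori play a similar role for link invariants in [KL].

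### 6.1 Crossing changes

We use three facts from [GGP], which hold in $N$ by [GL, Section 4].

- A bracket with a trivial leaf is zero.
- Modulo higher degree, a bracket is additive under cutting a leaf in two.
- Sliding an edge along a knot amounts to surgery on one additional Y–graph, lying near the knot and the Y–graph of that edge.

**Lemma 6.1.** *Let $G$ be a clover of degree $n$ in $N$.*

*(a) Suppose that $G$ has a single leaf $\ell$. Passing $\ell$ through an edge $e$ changes $[N,G]$ by an element of $\mathcal F_{n+1}$ with class $\pm\Psi_{n+1}(\Gamma)$. Here $\Gamma$ is obtained by deleting $\ell$ and attaching its edge to $e$, along $\ell$, at the crossing.*

*(b) Suppose that $G$ has no leaves. Passing an edge $e'$ through another edge $e$ changes $[N,G]$ by an element of $\mathcal F_{n+2}$ with class $\pm\Psi_{n+2}(\Gamma)$. Here $\Gamma$ is obtained by joining $e$ to $e'$ with a short new edge. If $e$ and $e'$ are oriented, and the new vertices are oriented accordingly, the sign is the sign of the crossing times a universal sign.*

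*Proof.* Place the Hopf pair of leaves $u,v$ of $e$ at the crossing. Passing a strand through a clasp is a $\Delta$–move [MN]. This is surgery on a Y–graph $Y$ whose leaves are meridians of the strand, of $u$ and of $v$. So the change is exactly $-[N,G\cup Y]$.

In (a), cut each of $\ell,u,v$ into a small piece that clasps a leaf of $Y$, and a remainder. A term containing a remainder has a trivial leaf on $Y$. The one term left is $\pm\Psi_{n+1}(\Gamma)$.

In (b), one leaf of $Y$ is a meridian of $e'$. Passing it through $e'$ makes it trivial, and turns $Y$ into a graph $Y_0$ with $[N,G\cup Y_0]=0$. Applying the first step again gives $[N,G\cup Y]=\pm[N,G\cup Y_0\cup Y']$ for a second Y–graph $Y'$. Now cut leaves as before. All of this takes place in a ball, where the picture depends only on the sign of the crossing. ∎

### 6.2 Spheres

Suppose that $\pi_2N\ne0$, and let $S$ be an essential embedded sphere. Let $G$ be a clover of degree one, consisting of a loop and a short edge that ends in a small trivial leaf on $S$. Sweep the leaf across $S$ until it is small and trivial again. The bracket is zero at both ends of this motion. By Lemma 6.1(a), $\ker\Psi_2$ contains a signed sum of theta graphs, one for each point where the loop meets $S$.

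Every theta graph is nonzero in $\mathcal A_2(\pi)$, as one sees by forgetting the map to $N$. If $S$ does not separate, choose a loop that meets it once. The sum is then a single theta graph.

If $S$ separates, then $\pi$ is a nontrivial free product. Choose a loop that meets $S$ twice and represents $xy$, with $x$ and $y$ nontrivial elements of the two factors. Put its vertex near one of the intersection points. The two theta graphs have holonomies $\langle xy\rangle$ and $\langle x,y\rangle$. The first group is cyclic and the second is not, so the graphs cannot cancel.

In both cases $\ker\Psi_2\neq0$.

### 6.3 Tori

Now let $N$ be aspherical and not hyperbolic.

**Lemma 6.2.** *There are a finite regular cover $N'$, with group $\pi'$, and commuting elements $a,b\in\pi'$ with the following properties. The torus they define is nonzero in $H_2(N';\mathbb Q)$, and every element of $\pi$ that normalizes $\langle a\rangle$ commutes with $b$.*

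*Proof.* If $N$ is flat, let $\pi'$ be the translation subgroup. Choose $a$ to be an eigenvector of no nontrivial element of the point group, and choose $b$ independent of $a$.

Otherwise, we first find a finite regular cover containing a nonseparating incompressible torus. If $N$ is Seifert fibred, take a circle bundle over a surface of positive genus. If not, $N$ contains an incompressible torus, whose group is separable [LN]. If this torus separates, pass to a finite quotient of $\pi$ in which the groups of both sides have larger image than that of the torus. In the corresponding cover every piece has at least two boundary tori, so some lifted torus is nonseparating.

Let $A\subset\pi'$ be the group of the nonseparating torus, and $\bar A$ its centralizer in $\pi$. We use the description of centralizers in [AFW]. The centralizer of $a\in A\smallsetminus\{1\}$ has an abelian subgroup of index at most two, except for finitely many directions in $A$, which are fibres of Seifert pieces. Outside these directions it is therefore either $\bar A\cong\mathbb Z^2$, or a Klein bottle group containing an element that acts on $\bar A$ as a reflection fixing $a$.

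The normalizer of $\bar A$ acts through a subgroup of $GL_2(\mathbb Z)$. This subgroup is finite or virtually cyclic, since any $\mathbb Z^2\rtimes\mathbb Z$ in $\pi$ has finite index. So the lines fixed by its reflections have at most two accumulation points in $\mathbb{RP}^1$. We can thus choose $a\in A$ with centralizer exactly $\bar A$.

If no element of $\pi$ inverts $a$, take any $b\in A$ independent of $a$. If $z$ inverts $a$, then $z^2\in\bar A$ is nontrivial and is fixed by $z$, so it is independent of $a$. Take for $b$ a nontrivial power of $z^2$ lying in $A$. ∎

**The choice of a second loop.** Replace $b$ by $b^2$, and let $\tau\colon T^2\to N$ be a generic map representing $(a,b)$. Intersection with its lift to $N'$ is a nonzero homomorphism $\phi\colon\pi'\to\mathbb Z$. The conjugates of $a^{\pm1}$ in $\pi$ form finitely many conjugacy classes of $\pi'$, so $\phi$ is bounded on them.

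Choose a finite index normal subgroup $\hat\pi$ of $\pi$ with $\hat\pi\subset\pi'$ and $a\notin\hat\pi$. Choose $c\in\hat\pi$ with $\phi(c)$ large and positive. Then $ac$ is not conjugate to $a^{\pm1}$, and this remains true if $c$ is conjugated within $\pi'$.

Represent $c$ by a knot transverse to $\tau$. The intersection points fall into classes indexed by the double cosets $g\in\langle a,b\rangle\backslash\pi/\langle c\rangle$. At a point of class $g$, the $a$–circle of the torus and the knot represent the pair $(a,c_g)$, where $c_g=gcg^{-1}$. The signed count $\iota(g)$ of such points is a homotopy invariant. Its sum over the double cosets in $\pi'$ is $\phi(c)$. So, after conjugating $c$ within $\pi'$, we have $\iota(1)\neq0$.

Suppose that $zaz^{-1}=a^{\epsilon}$ and $z'cz'^{-1}=c^{\delta}$, with $\epsilon,\delta=\pm1$. By Lemma 6.2, $z$ commutes with $b$. Since $N$ is aspherical, $z$ gives a homotopy from $\tau$ to a reparametrization of $\tau$ of degree $\epsilon$. Likewise $z'$ gives a homotopy from the knot to a reparametrization of degree $\delta$. Hence
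$$\iota(zz')=\epsilon\delta\,\iota(1).\tag{6}$$

**The relation.** Inserting a small bubble in a framed knot turns it into a clover shaped like a theta graph. Let $G_a$ and $G_c$ be the clovers obtained in this way from $a$ and $c$. Move $G_a$ once around $\tau$, keeping $G_c$ fixed. Since $b$ is a square, the framing returns changed by an even integer, and we restore it by self-crossings. The clover $G_a\cup G_c$ is then back in its initial position, so the changes in its bracket add up to zero.

A self-crossing of $G_a$ is treated as in Lemma 6.1(b), with an edge slide supplying the second Y–graph. The new leaves bound discs that miss $G_c$, so a self-crossing contributes only disconnected graphs of degree 6. The crossings with $G_c$ are given by Lemma 6.1(b). We obtain
$$X=\sum_g\iota(g)\,\Gamma_g+(\text{disconnected graphs})\ \in\ \ker\Psi_6,$$
where $\Gamma_g$ is the dumbbell with loops $a$ and $c_g$ and with a bubble on each loop.

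**The relation is nonzero.** Let $Q(x,y)$ be the pair of pants, mapped to $N$, whose boundary curves represent $x$, $y$ and $(xy)^{-1}$. Thicken a trivalent graph to an oriented surface in all possible ways, with a minus sign for each vertex whose cyclic order is reversed. This signed sum respects AS and IHX [B]. Let $w$ count, with these signs, the thickenings that are homeomorphic to $Q(a,c)$ with two small discs removed. The homeomorphism must respect the maps to $N$ up to homotopy, and it may reverse orientation.

The weight system $w$ vanishes on disconnected graphs. In a planar thickening of $\Gamma_g$, each bubble bounds a hole, and this happens in two ways of equal sign. The dumbbell has four thickenings: two give $Q(a,c_g)$, and two of the opposite sign give $Q(a,c_g^{-1})$. So, up to a sign independent of $g$,
$$w(\Gamma_g)=8\sum\{\delta=\pm1 : Q(a,c_g^{\delta})\cong Q(a,c)\}.$$

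An equivalence $Q(a,c_g^\delta)\cong Q(a,c)$ must match the second boundary curves, because these are the only ones in $\hat\pi$. It must then match the first ones, because $ac$ is not conjugate to $a^{\pm1}$. A homeomorphism of a pair of pants that preserves each boundary curve is isotopic to the identity or to the reflection. Therefore $(a,c_g^\delta)$ is conjugate to $(a^\epsilon,c^\epsilon)$ for some $\epsilon=\pm1$.

This means that $g=zz'$, where $zaz^{-1}=a^\epsilon$ and $z'cz'^{-1}=c^{\epsilon\delta}$. By (6), $\delta\,\iota(g)=\iota(1)$. So all the terms that contribute to $w(X)$ are equal and nonzero, and $g=1$, $\delta=1$ is one of them. Hence $w(X)\ne0$ and $\ker\Psi_6\ne0$.

*Proof of Theorem 3.* We have found kernels in degrees 2 and 6 respectively. Connected sum with homology spheres respects the filtration [GL, Section 3.2], so the kernel is closed under disjoint union with a theta graph in a ball. This operation is injective, because $\bigoplus_n\mathcal A_n(\pi)$ is the symmetric algebra on its connected part. So the kernel is nonzero in all higher even degrees. ∎

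**Remark 6.3.** For $N=T^3$ the relation can be seen directly. Let $a,b,c$ be the coordinate directions. Translating $G_a$ through one period in the direction $b$ crosses $G_c$ exactly once, so $\Psi_6(\Gamma_1)=0$.

**Remark 6.4.** The remaining hyperbolic case would follow from Theorem 4 if Proposition 4.1 held for all connected diagrams. We do not know whether it does. The first unknown case is that of three-loop diagrams with non-free holonomy.
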